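# Symplectic capacities of pinched convex domains, and convex counterexamples to Viterbo's conjecture near the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abbondandolo, Benedetti and Edtmair proved that all normalized symplectic capacities agree on an unspecified $C^2$-neighborhood of the ball in $\mathbb C^n$. We prove the same conclusion under an explicit pinching condition that does not depend on $n$. We also prove it on a $C^2$-neighborhood of every strongly convex circle-invariant domain, and hence of every ellipsoid. In the other direction, we construct convex domains with uniformly pinched curvature that converge to the ball in $C^{1,\alpha}$ for all $\alpha<1$ and violate Viterbo's inequality.

## 1. Introduction

Let $n\ge2$. We use the real inner product on $\mathbb C^n$, the form $\omega(u,v)=\langle iu,v\rangle$ and its primitive $\lambda_z=\frac12\omega(z,\cdot)$. Put
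$$B=\{|z|<1\},\qquad Z=\{|z_1|<1\},\qquad V=\mathbb C^n\setminus\{0\},\qquad N(z)=\tfrac12|z|^2 .$$
A *domain* is a bounded open neighborhood $K$ of $0$ whose boundary is smooth and transverse to the rays. We write $K=\{H_K<\frac12\}$ with $H_K$ positively 2-homogeneous, and measure $C^k$-distances using $H_K|_{\partial B}$. The domain is *strongly convex* if $D^2H_K>0$ on $V$. The least action of a closed characteristic on $\partial K$ is denoted by $\operatorname{sys}(K)$.

Call $K$ **sandwiched** if there are $r>0$ and symplectomorphisms $\phi,\psi$ of $\mathbb C^n$ with
$$\phi(rB)\subset K\subset\psi(rZ).$$
Then every normalized capacity of $K$ equals $\pi r^2$. If $K$ is convex, this number is $\operatorname{sys}(K)$, because the Hofer–Zehnder capacity is normalized and equals $\operatorname{sys}$ on smooth convex domains [HZ]. In particular $K$ then satisfies Viterbo's inequality $\operatorname{sys}(K)^n\le n!\operatorname{vol}(K)$ [V].

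### Previous results

The main theorem of [ABE] says that all domains in some $C^2$-neighborhood of $B$ are sandwiched. It followed $C^3$-local results in [ABHS, AB, E], and it gives no size for the neighborhood. It is also shown in [ABE] that capacities can differ on domains $C^1$-close to $B$, but that construction does not provide convexity.

Capacities also agree under exact symmetry assumptions: on convex circle-invariant domains (Ostrover, see [GHR]), on monotone toric domains [GHR, CGH], and on dynamically convex domains in $\mathbb C^2$ with a Hopf-type circle symmetry [MRV]. Symmetric polar products have Gromov width $4$ [O]. For convex domains in $\mathbb C^2$, the cylindrical capacity equals $\operatorname{sys}$ [AEK], and Viterbo's inequality holds under quaternion symmetry [CT].

For general convex domains, Viterbo's inequality fails [HKO]. Matijević [M, Question 6] asks whether generalized Zoll convex bodies, such as the ball, are still local maximizers of $\operatorname{sys}^n/\operatorname{vol}$ among convex bodies in the Hausdorff topology.

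### New results

**Theorem A.** *A domain $K\subset\mathbb C^n$ is sandwiched in each of the following cases.*

*(a) There is $a>0$ such that $aI\le D^2H_K\le\frac32aI$ on $V$.*

*(b) $K$ is sufficiently $C^2$-close to a given strongly convex domain $K_0$ that satisfies $e^{it}K_0=K_0$ for all $t$.*

Each part contains [ABE, Theorem 1]. Part (a) is explicit, independent of the dimension, and assumes no symmetry. Part (b) covers a neighborhood of every ellipsoid, after a linear symplectic change of coordinates.

**Corollary.** *If all principal curvatures of a smooth convex body in $\mathbb C^n$ lie in one interval $[k,\frac{11}{10}k]$, then all its normalized capacities coincide.*

**Theorem B.** *There is an absolute constant $\Lambda$ such that, for every $n\ge2$ and all sufficiently small $\epsilon>0$, there are strongly convex domains $K_\epsilon\subset\mathbb C^n$ with these properties:*

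1. *the principal curvatures of $\partial K_\epsilon$ lie in $[\Lambda^{-1},\Lambda]$;*
2. *$K_\epsilon\to B$ in $C^{1,\alpha}$ for every $\alpha<1$ as $\epsilon\to0$;*
3. *$\operatorname{sys}(K_\epsilon)=\pi$ and $\operatorname{vol}(K_\epsilon)<\operatorname{vol}(B)$.*

*In particular, the Gromov width of $K_\epsilon$ is smaller than its Hofer–Zehnder capacity.*

Thus $C^2$-closeness in [ABE] cannot be weakened to $C^{1,\alpha}$-closeness even for convex domains, and the general case of Matijević's question has a negative answer. Moreover, the optimal pinching constant in the Corollary lies between $11/10$ and $\Lambda^2$ in every dimension. We do not determine it. Our examples are not centrally symmetric.

**Sources of the methods.** Theorem A uses the finite-dimensional reduction of Amann and Zehnder [AZ]. The idea of combining averaging with Moser's argument, and absorbing the error by an inequality $|dS|^2\le C(S-\min S)$, comes from [ABE]. In Theorem B, the passage from a Hamiltonian with suitable actions and Calabi invariant to a domain follows [ABHS, ABE]. The new ingredient there is a *convex* Hamiltonian with these properties.

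**Conventions.** The Hamiltonian vector field of $H$ is $X_H=i\nabla H$, so $\iota_{X_H}\omega=-dH$. We put $\mathbb T=\mathbb R/2\pi\mathbb Z$. Homogeneous always means positively homogeneous. Linear maps and bilinear forms carry the operator norm.

## 2. Two lemmas

**Lemma 1** (see [ABE, §6]). *Let $m\geq1$, and let $\Phi$ be a 1-homogeneous symplectomorphism of $\mathbb C^m\setminus\{0\}$ that is isotopic to the identity through such maps. Then $\Phi$ agrees, outside any given ball around $0$, with a symplectomorphism of $\mathbb C^m$.*

*Proof.* The isotopy preserves $\lambda$, so it is Hamiltonian. Cut off its Hamiltonian sufficiently close to $0$. ∎

For $m=1$ the isotopy always exists, since $\Phi(re^{it})=rf'(t)^{-1/2}e^{if(t)}$ for an orientation-preserving circle diffeomorphism $f$.

**Lemma 2.** *Let $\omega_s=\omega_0+s\,d\eta$, $0\le s\le1$, be symplectic forms on a manifold. Suppose that the field $X_s$ defined by $\iota_{X_s}\omega_s=-\eta$ has a complete flow $\phi_s$. Let $Y$ be a vector field with $\iota_Y\omega_0=-dP$, let $R$ be a function, and put*
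$$F_s=P+s\,\eta(Y)+s^2R .$$
*Then $\phi_s^*\omega_s=\omega_0$ and*
$$\frac{d}{ds}(F_s\circ\phi_s)=s\,\big[\,2R+(\mathcal L_Y\eta+s\,dR)(X_s)\big]\circ\phi_s. \tag{1}$$

*Proof.* The first claim is Moser's argument. Cartan's formula gives
$$\iota_Y\omega_s+dF_s=s\mathcal L_Y\eta+s^2dR.$$
Evaluate this on $X_s$, and use $\omega_s(Y,X_s)=\eta(Y)=\partial_sF_s-2sR$. ∎

## 3. Two embedding criteria

In this section $H:V\to(0,\infty)$ is smooth and 2-homogeneous, and $H(0)=0$.

### 3.1. Balls

Let $Y(z)=iz$, with flow $\rho_t(z)=e^{it}z$. For a form $\alpha$ on $V$ put
$$\bar\alpha=\frac1{2\pi}\int_0^{2\pi}\rho_t^*\alpha\,dt,\qquad \mathcal K\alpha=\frac1{2\pi}\int_0^{2\pi}(t-\pi)\rho_t^*\alpha\,dt .$$
Both operators commute with $d$ and $\iota_Y$. Integration by parts gives $\mathcal K\mathcal L_Y\alpha=\alpha-\bar\alpha$.

Given a smooth 1-homogeneous map $\Psi:V\to V$, define
$$\Omega=\Psi^*\omega,\qquad P=\overline{\Psi^*\lambda}(Y),\qquad S=P-\overline{H\circ\Psi},$$
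$$E=\iota_Y\Omega+d(H\circ\Psi),\qquad \eta=\mathcal KE .$$
Invariance of $\overline{\Psi^*\lambda}$ gives $\iota_Y\bar\Omega=-dP$. Also $dE=\mathcal L_Y\Omega$ and $E(Y)=\mathcal L_Y(H\circ\Psi)$. Hence
$$\bar E=-dS,\quad d\eta=\Omega-\bar\Omega,\quad \eta(Y)=H\circ\Psi-\overline{H\circ\Psi},\quad \mathcal L_Y\eta=E-\bar E. \tag{2}$$

**Proposition 3.** *Suppose that on $V$*
$$\|D\Psi-I\|\le\tfrac12,\qquad \|\Omega-\omega\|\le\tfrac58,\qquad \tfrac43|\eta|\big(|E-\bar E|+|dS|\big)\le S. \tag{3}$$
*Then some symplectomorphism of $\mathbb C^n$ maps $B$ into $\{H<\frac12\}$.*

*Proof.* The first inequality makes $\Psi$ a diffeomorphism of $V$. By the second, every convex combination of $\omega$, $\Omega$ and $\bar\Omega$ is within $5/8$ of $\omega$, and so is symplectic. The Moser fields below are 1-homogeneous, hence complete on $V$.

Apply Lemma 2 to $\bar\Omega$, $\eta$, $P$ and $R=-S$. By (2), $\omega_1=\Omega$ and $F_1=H\circ\Psi$. Since $|X_s|\le\frac83|\eta|$, the third inequality in (3) makes (1) nonpositive. We obtain $\phi$ with
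$$\phi^*\Omega=\bar\Omega,\qquad H\circ\Psi\circ\phi\le P .$$
Next apply Lemma 2 to $\omega$, the invariant form $\overline{\Psi^*\lambda}-\lambda$, the function $N=\lambda(Y)$, and $R=0$. We obtain $\phi'$ with $\phi'^*\bar\Omega=\omega$ and $P\circ\phi'=N$. Thus $\Phi=\Psi\circ\phi\circ\phi'$ is a homogeneous symplectomorphism with $H\circ\Phi\le N$.

For $u\in[0,1]$ put $\Psi_u=(1-u)\,\mathrm{id}+u\Psi$ and $H_u=(1-u)N+uH$. The form
$$\Psi_u^*\omega-\omega=u(\Omega-\omega)-u(1-u)(\Psi-\mathrm{id})^*\omega$$
has norm at most $\frac58+\frac1{16}<1$. So the two Moser constructions can be carried out for $(\Psi_u,H_u)$. They give a homogeneous symplectic isotopy from the identity to $\Phi$. Lemma 1 now gives a symplectomorphism of $\mathbb C^n$ mapping $B$ onto $\Phi(B\setminus\{0\})\cup\{0\}\subset\{H<\frac12\}$. ∎

### 3.2. Cylinders

**Proposition 4.** *Suppose $D^2H\ge aI$ with $a>0$. Let $\gamma=(\gamma_1,c):\mathbb T\to\mathbb C\times\mathbb C^{n-1}$ be an orbit of $X_H$ with $H(\gamma)=\frac12$. Suppose that $\gamma_1$ avoids $0$ and has winding number one, and that*
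$$|\dot c|^2+|c||\ddot c|<a\,(1-2|c||\dot c|)\quad\text{on }\mathbb T. \tag{4}$$
*Then $\{H<\frac12\}\subset\psi(Z)$ for some symplectomorphism $\psi$ of $\mathbb C^n$.*

*Proof.* Choose $a'\in(0,a)$ and $\ell>1$ with
$$\ell\big(|\dot c|^2+|c||\ddot c|+2a'|c||\dot c|\big)\le a'. \tag{5}$$
For a small $r_0>0$, choose a smooth function $h$ with $0\le h(r)\le r$, with $h=0$ near $0$ and $h(r)=r$ for $r\ge r_0$, and with $g:=hh'/r\in[0,\ell]$. One can take $h=r\chi(\log r)$, where $\chi$ increases slowly from $0$ to $1$.

Put $j(t)=\omega(c,\dot c)$. By (5), $\ell|j|\le\frac12$. Since $\omega(\gamma,\dot\gamma)=2H(\gamma)=1$, we have $\omega(\gamma_1,\dot\gamma_1)=1-j>0$. So $\arg\gamma_1$ is a diffeomorphism of the circle. Define
$$C(re^{it})=h(r)c(t),\qquad \Gamma(re^{it})=\Big(\frac{r^2-h^2j}{1-j}\Big)^{1/2}\gamma_1(t).$$
Then $\Gamma^*\lambda+C^*\lambda=\frac12r^2dt$. Since $\partial_r(r^2-h^2j)=2r(1-gj)>0$, the map $\Gamma$ is a diffeomorphism of $\mathbb C\setminus\{0\}$. Near $0$ it is homogeneous and symplectic. By Lemma 1 we may modify it symplectically, inside the disc where $h=0$, to a diffeomorphism of $\mathbb C$.

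The diffeomorphism $\Theta(\zeta,v)=(\Gamma(\zeta),C(\zeta)+v)$ of $\mathbb C\times\mathbb C^{n-1}$ satisfies
$$\Theta^*\omega=\omega+d\eta,\qquad \eta=\omega(v,dC)=h'p\,dr+h\dot p\,dt,$$
where $\zeta=re^{it}$ and $p=\omega(v,c(t))$. The interpolating forms are
$$\omega_s=\omega+s\,d\eta=\Delta\,r\,dr\wedge dt+(v+sC)^*\omega,\qquad \Delta=1-s^2gj\ge\tfrac12 .$$
They are symplectic, and their Moser field has components
$$X^r=-\frac{h\dot p}{r\Delta},\qquad X^t=\frac{h'p}{r\Delta},\qquad X^v=\frac{sg}{\Delta}(\dot p\,c-p\,\dot c).$$
This field vanishes near $r=0$ and has norm $O(|v|)$, so it is complete.

Apply Lemma 2 with $Y=\partial_t$, $P=\frac12r^2$ and $R=\frac{a'}2|v|^2$. We have
$$(\mathcal L_Y\eta+s\,dR)(X_s)=\frac g\Delta\Big[p\ddot p-\dot p^2+s^2a'\big(\dot p\langle v,c\rangle-p\langle v,\dot c\rangle\big)\Big].$$
The expression in round brackets is the determinant of the planar vectors $(\langle v,c\rangle,p)$ and $(\langle v,\dot c\rangle,\dot p)$. Their lengths are at most $|v||c|$ and $|v||\dot c|$. By (5), the whole expression has absolute value at most
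$$\frac{\ell(|c||\ddot c|+|\dot c|^2+a'|c||\dot c|)}{1-\ell|c||\dot c|}\,|v|^2\le a'|v|^2=2R .$$
So (1) is nonnegative. Therefore $\{F_1<\frac12\}\subset\phi_1(Z)$, where
$$F_1=\tfrac12r^2+h\dot p+\tfrac{a'}2|v|^2 .$$

It remains to show that $H\circ\Theta<\frac12$ implies $F_1<\frac12$. For $r\ge r_0$ we have $\Theta=r\gamma(t)+(0,v)$. Strong convexity and $\nabla H(\gamma)=-i\dot\gamma$ give
$$H\circ\Theta\ge\tfrac12r^2+r\dot p+\tfrac a2|v|^2\ge F_1 .$$
For $r<r_0$, the bound $H\ge aN$ shows that $H\circ\Theta<\frac12$ forces $|v|\le a^{-1/2}+O(r_0)$. Then $F_1\le a'/(2a)+O(r_0)<\frac12$ if $r_0$ is small. Take $\psi=\Theta\circ\phi_1$. ∎

## 4. Proof of Theorem A

### 4.1. The reduction

Write loops as $x=\sum_k\hat x_ke^{ikt}$ with $\hat x_k\in\mathbb C^n$. Given $z$, we seek a loop $x$ and a vector $\mu$ with
$$-i\dot x-\nabla H(x)=e^{it}\mu,\qquad \hat x_1=z. \tag{6}$$
For any $q\in(0,2)$ this is equivalent to
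$$x=e^{it}z+T_q\big(\nabla H(x)-qx\big),\qquad T_qf=\sum_{k\ne1}\frac{\hat f_k}{k-q}e^{ikt}. \tag{7}$$
The operator $T_q$ has $L^2$-norm $1/\min(q,2-q)$. It maps $L^2$ boundedly to $W^{1,2}$, so it is compact on $C^0$.

Suppose $x$ is a nowhere vanishing solution along which $\|D^2H-qI\|<\min(q,2-q)$. The linearization of (7) on $C^0$ is then injective and of the form identity minus compact. It is therefore invertible, and the implicit function theorem applies at $x$.

Now suppose that on an open circle-invariant cone we have a smooth family of solutions $(x^z,\mu(z))$ with
$$x^{re^{is}z}(t)=r\,x^z(t+s).$$
Put $\Psi(z)=x^z(0)$, so that $x^z(t)=\Psi(e^{it}z)$. For a tangent vector $\zeta$, let $\xi=D_zx^z\,\zeta$. Then $\hat\xi_1=\zeta$. In the notation of §3.1, (6) gives
$$(\rho_t^*E)(\zeta)=\langle i\dot x+\nabla H(x),\xi\rangle=-\langle\mu,e^{-it}\xi(t)\rangle .$$
Consequently
$$\nabla S=\mu,\qquad (E-\bar E)(\zeta)=-\langle\mu,(D\Psi-I)\zeta\rangle,\qquad \eta=-\langle\mu,dM\rangle, \tag{8}$$
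where
$$M(z)=\frac1{2\pi}\int_0^{2\pi}(t-\pi)\big(e^{-it}x^z(t)-z\big)dt,\qquad dM(\zeta)=\sum_{k\ne1}\frac{\hat\xi_k}{i(k-1)} .$$

### 4.2. Proof of part (a)

After a dilation, $I\le D^2H_K\le\frac32I$. For $a\in[\frac23,1]$ put
$$H=aH_K,\qquad b=\tfrac32a,\qquad q=\tfrac54a,\qquad \delta=\tfrac14a .$$
The map $\nabla H-q\,\mathrm{id}$ is $\delta$-Lipschitz. So the right side of (7) is a contraction of $L^2$, with constant at most $1/3$. Its unique fixed point $x^z$ lies in $W^{1,2}$ and has the required equivariance.

**The linear estimate.** Suppose $-i\dot\xi-A(t)\xi=e^{it}\nu$, where $A$ is measurable and symmetric with $aI\le A\le bI$. Applying Parseval's identity to $\|(A-q)\xi\|_2\le\delta\|\xi\|_2$ gives
$$\sum_{k\ne1}(k-a)(k-b)|\hat\xi_k|^2+|\nu-(1-q)\hat\xi_1|^2\le\delta^2|\hat\xi_1|^2. \tag{9}$$
For $k\ne1$ we have
$$\frac{(k-a)(k-b)}{\delta^2}=\Big(\frac{4k}a-5\Big)^2-1\ge(4k-5)^2-1\ge8,$$
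and
$$\sum_{k\ne1}\frac1{(4k-5)^2-1}=\frac12\sum_{j\ge1}\frac1{4j^2-1}=\frac14 .$$
With the Cauchy–Schwarz inequality, (9) therefore yields
$$\sum_{k\ne1}|\hat\xi_k|\le\tfrac12|\hat\xi_1|,\qquad \sum_{k\ne1}|\hat\xi_k|^2\le\tfrac18|\hat\xi_1|^2,\qquad |\nu-(1-q)\hat\xi_1|\le\delta|\hat\xi_1|. \tag{10}$$

Since $\nabla H(x)=D^2H(x)x$, the loop $x^z$ itself solves such a linear equation; set $A=qI$ wherever $x^z=0$. Hence $|x^z(t)-e^{it}z|\le|z|/2$. So $x^z$ does not vanish for $z\in V$. By §4.1 it depends smoothly on $(z,a)$.

**The ball.** Apply (10) to $\xi=D_zx^z\,\zeta$ and $\nu=D\mu\,\zeta$. Using $\bar\Omega(\zeta,\zeta')=\sum_k\omega(\hat\xi_k,\hat\xi'_k)$ and $D^2S=D\mu$, we obtain
$$\|D\Psi-I\|\le\tfrac12,\qquad \|dM\|\le\tfrac12,\qquad \|\bar\Omega-\omega\|\le\tfrac18,$$
$$(1-b)I\le D^2S\le(1-a)I .$$
In particular $\|D\mu\|\le\frac12$. By (2) and (8),
$$\|\Omega-\bar\Omega\|=\|d\eta\|\le2\|D\mu\|\|dM\|\le\tfrac12 .$$
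So the first two inequalities of (3) hold.

The function $S$ is 2-homogeneous, so $(1-b)N\le S\le(1-a)N$. Thus $S\ge0$ when $a=\frac23$, and $S\le0$ when $a=1$. By continuity we can fix $a$ with $\min_{\partial B}S=0$.

Since $S\geq0$ and $D^2S\le\frac13I$,
$$0\le S(z-3\mu)\le S(z)-\tfrac32|\mu|^2 .$$
By (8), the left side of the third inequality in (3) is at most
$$\tfrac43\cdot\tfrac12|\mu|\cdot\tfrac32|\mu|=|\mu|^2\le S.$$
Proposition 3 embeds $B$ into $\{H<\frac12\}$.

**The cylinder.** Let $z_*\in V$ be a zero of $S$. It is a minimum, so $\mu(z_*)=0$ and $\gamma=x^{z_*}$ is an orbit of $X_H$. Rescale $z_*$ so that $H(\gamma)=\frac12$. After a unitary change of coordinates, $z_*=(r_*,0)$ with $r_*>0$. Write $\gamma=(\gamma_1,c)$. Since $|\gamma-e^{it}z_*|\le r_*/2$, the curve $\gamma_1$ winds once around $0$.

Both $\xi=\gamma$ and $\xi=\dot\gamma$ satisfy (9) with $\nu=0$ and $|\hat\xi_1|=r_*$. Put $\alpha=1-a$ and $\beta=b-1$. These are nonnegative, and $3\alpha+2\beta=1$. With $f(y)=(1+\alpha y)(1-\beta y)$, inequality (9) reads
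$$\sum_{k\ne1}(k-1)^2f\big(\tfrac1{k-1}\big)|\hat\xi_k|^2\le\alpha\beta r_*^2 .$$
The function $f$ is concave. Its values at $\pm1$ are positive and satisfy
$$f(1)=12\alpha^2+10\alpha\beta+2\beta^2\ge19\alpha\beta,\qquad f(-1)=6(\alpha+\beta)^2\ge19\alpha\beta .$$
Hence $\sum(k-1)^2|\hat\xi_k|^2\le r_*^2/19$.

Averaging $\omega(\gamma,\dot\gamma)=1$ gives $1=\sum k|\hat\gamma_k|^2\ge\frac{18}{19}r_*^2$. So $r_*<1.03$ and $\sum(k-1)^2|\hat\xi_k|^2\le\frac1{18}$. Since $\dot\gamma$ has no constant Fourier mode, Cauchy–Schwarz gives
$$|c|\le\sqrt{\frac{\pi^2/3}{18}}<0.43,\qquad |\dot c|\le|\dot\gamma-ie^{it}z_*|\le\sqrt{\frac{\pi^2/3-1}{18}}<0.36 .$$
In particular $|\dot\gamma|<1.4$. From $\ddot\gamma=iD^2H(\gamma)\dot\gamma$ we get $|\ddot c|\le q|\dot c|+\delta|\dot\gamma|<0.8a$. As $a\ge\frac23$,
$$|\dot c|^2+|c||\ddot c|<0.54a<0.69a<a(1-2|c||\dot c|).$$
Proposition 4 applies. So $\{H<\frac12\}$, which is a dilate of $K$, is sandwiched. ∎

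### 4.3. Proof of part (b)

Let $H_0$ be the multiple of $H_{K_0}$ for which $S_0=N-H_0$ has minimum $0$ on $\partial B$. At the zeros of $S_0$ in $V$ we have $0<D^2H_0\le I$. Put
$$U_l=\{z\in V: S_0(z)\le l\sigma|z|^2\},$$
where $\sigma>0$ is so small that $\|D^2H_0-I\|<1$ on $U_3$. Below, $o(1)$ refers to $H\to H_0$ in $C^2$, and is uniform on $\partial B$.

For $H=H_0$, equation (6) has the solution $x=e^{it}z$, $\mu=\nabla S_0(z)$. The right side of (7) is a $C^1$ function of $(H,z,x)$, with the $C^2$-norm on $H$ and the $C^0$-norm on nonvanishing loops. Apply the implicit function theorem with $q=1$ along the compact set $U_3\cap\partial B$.

For smooth $H$ close to $H_0$ this gives locally unique solutions $x^z$, $z\in U_3$. They are smooth in $z$, and equivariant by uniqueness. Moreover $x^z-e^{it}z$ and $\mu-\nabla S_0$ are $o(1)$, together with their first $z$-derivatives.

Let $\chi$ be a smooth cutoff function of $S_0/|z|^2$ that equals $1$ on $U_2$ and is supported in the interior of $U_3$. Set
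$$\Psi(z)=z+\chi(z)\big(x^z(0)-z\big).$$
Then $\Psi\to\mathrm{id}$ in $C^1$, so the first two inequalities of (3) hold. Also $S=S_0+o(1)$ and $E=-dS_0+o(1)$. Since $S_0$ is invariant, $\eta=o(1)$.

The number $\min_{\partial B}S$ depends continuously on $H$, and it equals $(1-\tau)/2$ for $H=\tau H_0$. After multiplying $H$ by a constant $1+o(1)$, we may therefore assume that it is $0$.

We check the third inequality of (3). By homogeneity it suffices to do so on $\partial B$. Outside $U_1$ it holds because $S\ge\sigma/2$ and $\eta=o(1)$. On $U_1$, its left side is $o(1)|\mu|^2$ by (8). On a fixed neighborhood of $U_1\cap\partial B$ inside $U_2$, both $\mu=\nabla S$ and $D^2S$ are bounded uniformly in $H$. So for a large fixed $C$,
$$0\le S(z-\mu/C)\le S(z)-|\mu|^2/(2C)\qquad\text{on }U_1\cap\partial B.$$
This proves (3).

A zero $z_*\in\partial B$ of $S$ lies in $U_1$ and gives an orbit $\gamma=e^{it}z_*+o(1)$. Since $\nabla S_0(z_*)=o(1)$, we have $\dot\gamma=ie^{it}z_*+o(1)$ and $H(\gamma)=\frac12+o(1)$. Also $\ddot\gamma$ is uniformly bounded. After rescaling $\gamma$ and rotating as in §4.2, $c$ and $\dot c$ are $o(1)$, while $D^2H$ is uniformly positive. So (4) holds. Propositions 3 and 4 finish the proof. ∎

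### 4.4. Proof of the Corollary

Rescale so that the radii of curvature lie in $[1,1.1]$, and let $h$ be the support function of the body $K$. The functions $h-|\cdot|$ and $1.1|\cdot|-h$ are convex. They are therefore support functions of compact convex sets $L,L'$ with $L+L'=0.1\bar B$. Since $0\in L+L'$, we can translate $K$ so that $0\in L\cap L'$.

For a unit vector $u$ we then have $1\le h(u)\le1.1$, and $\nabla h(u)=hu+v$ with $v\perp u$ and $|v|\le0.1$. For $\xi\perp u$, the Hessian of $h^2/2$ at $u$ takes on $su+\xi$ the value
$$(hs+\langle v,\xi\rangle)^2+h\,D^2h(\xi,\xi).$$
This lies between $1$ and $1.21$ times $(s+\langle v,\xi\rangle/h)^2+|\xi|^2$. The latter is within a factor $e^{\pm0.1}$ of $s^2+|\xi|^2$, because the shear involved is the exponential of a matrix whose symmetric part has norm at most $0.05$.

Finally, $H_K$ is the Legendre transform of $h^2/2$, so their Hessians are mutually inverse at corresponding points. Since $1.21e^{0.2}<\frac32$, Theorem A(a) applies. ∎

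## 5. Proof of Theorem B

For a time-periodic Hamiltonian $G$ and a closed curve $x$, put
$$\mathcal A_G(x)=\int x^*\lambda-\int G_t(x(t))\,dt .$$
A *closed orbit* will mean one that closes after one period of $G$.

**Proposition 5.** *There are absolute constants $0<c_0<1<C_0$ such that for every $m\ge1$ there is $g\in C_c^\infty(\mathbb T\times\mathbb C^m)$ for which $G=N+g$ satisfies:*

1. *$c_0I\le D^2G_t\le C_0I$;*
2. *every closed orbit of $G$ has nonnegative action;*
3. *$\int_{\mathbb T\times\mathbb C^m}g>0$.*

We will use the following change of frame. Let $A_t$ be a loop of linear symplectic maps generated by quadratic forms $Q_t$. The orbits of $Q_t+U_t\circ A_t^{-1}$ are the curves $x=A_tw(t)$, where $w$ is an orbit of $U$. Corresponding closed orbits have equal actions, because $\lambda(\dot x)=Q_t(x)+\lambda(\dot w)$.

### Step 1. An arithmetic inequality

Let $|x|_{\mathbb Z}$ be the distance from $x$ to $\mathbb Z$. For all real $x,y$,
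$$|x|_{\mathbb Z}^2+|y|_{\mathbb Z}^2+|x-y|_{\mathbb Z}^2+|x+y-\tfrac13|_{\mathbb Z}^2\le\tfrac{23}{36}. \tag{11}$$
Indeed, the lines on which one of the four arguments lies in $\frac12+\mathbb Z$ cut the plane into bounded convex polygons. The left side is convex on each, so its maximum is attained at a vertex. Modulo $\mathbb Z^2$ and the exchange of $x$ and $y$, the vertices are
$$(\tfrac12,\tfrac12),\quad(\tfrac12,0),\quad(\tfrac12,\tfrac13),\quad(\tfrac23,\tfrac16).$$
The values there are $\frac{22}{36},\frac{19}{36},\frac{23}{36},\frac{23}{36}$. The construction below works because $\frac{23}{36}<\frac23$.

### Step 2. Four convex shears

Consider the 1-periodic function equal to $\frac32x(1-x)-\frac{49}{200}$ on $[0,1]$. It has mean $\frac1{200}$, and its distributional second derivative is at least $-3$. Mollify it slightly and multiply it by a constant $\vartheta<1$ close to $1$. This gives a smooth 1-periodic function $u$ with
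$$\int_0^1u>0,\qquad u(0)\le-\tfrac6{25},\qquad u''\ge-3\vartheta .$$
Put $u_1(x)=u(x+\frac13)$ and $u_2=u_3=u_4=u$. The functions $f_j(x)=\frac32x^2+u_j(x)$ are convex.

In $\mathbb C=\mathbb R^2$ let
$$b_1=(1,0),\quad b_2=(1,-1),\quad b_3=(0,1),\quad b_4=(1,1).$$
Run the Hamiltonians $f_j(\omega(z,b_j))$ for unit time each, in the order $j=1,2,3,4$.

*Claim: every closed orbit has action at least $1/600$.*

During the $j$-th stage, $x_j=\omega(z,b_j)$ is constant, and $z$ moves by $3p_jb_j$, where $3p_j=f_j'(x_j)$. The orbit closes exactly when
$$p_1=-(p_2+p_4),\qquad p_3=p_2-p_4 .$$
We compute the signed area of this quadrilateral in two ways. Integrating $\lambda$ along the edges gives $\oint\lambda=\frac32\sum p_jx_j$. Cutting along a diagonal gives
$$\oint\lambda=-\tfrac92(p_1p_2+p_3p_4)=\tfrac92(p_2^2+p_4^2)=\tfrac32\sum p_j^2 .$$
By convexity of $f_j$, for any real numbers $y_j$,
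$$\mathcal A=\sum_j\Big(3p_jx_j-f_j(x_j)-\tfrac32p_j^2\Big)\ge\sum_j\Big(-\tfrac32(p_j-y_j)^2-u_j(y_j)\Big).$$
Choose $y_1\in-\frac13+\mathbb Z$ and $y_2,y_3,y_4\in\mathbb Z$ nearest to the corresponding $p_j$. Then (11), with $(x,y)=(p_2,p_4)$, gives
$$\mathcal A\ge-\tfrac{23}{24}+\tfrac{24}{25}=\tfrac1{600}.$$

### Step 3. The underlying linear loop

If the $u_j$ are omitted, the time-one maps of the four stages are
$$T_1=\begin{pmatrix}1&-3\\0&1\end{pmatrix},\quad T_2=\begin{pmatrix}-2&-3\\3&4\end{pmatrix},\quad T_3=\begin{pmatrix}1&0\\3&1\end{pmatrix},\quad T_4=\begin{pmatrix}4&-3\\3&-2\end{pmatrix}.$$
One checks that $T_4T_3T_2T_1=I$; this is the classical relation among the four cusps of $\Gamma(3)$. So the linear flow is a piecewise smooth loop $A_t$ in $SL_2(\mathbb R)$. The orbit of $(1,0)$ is the triangle with vertices $(1,0)$, $(-2,3)$, $(-2,-3)$, which winds once around $0$.

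Any path in $SL_2(\mathbb R)$ can be written as
$$A_tz=(1-|\beta|^2)^{-1/2}(e^{i\theta}z+\beta\bar z),\qquad \theta(t)\in\mathbb R,\quad |\beta(t)|<1 .$$
Put $\mathsf v(\beta)^2=|\dot\beta|^2+\langle\beta,\dot\beta\rangle^2/(1-|\beta|^2)$. The generating quadratic form satisfies $iD^2Q_t=\dot A_tA_t^{-1}$, and direct computation gives
$$\det D^2Q_t=\frac{\dot\theta^2-\mathsf v(\beta)^2}{1-|\beta|^2},\qquad \operatorname{tr}D^2Q_t=\frac{2(\dot\theta-\omega(\beta,\dot\beta))}{1-|\beta|^2}. \tag{12}$$
In particular, $Q_t$ is positive definite if $\dot\theta>\mathsf v(\beta)$.

On each stage of our loop the determinant is zero and the trace is positive, so $\dot\theta=\mathsf v(\beta)>0$. By the winding number computed above, $\theta$ increases by $2\pi$ in total. From now on we use $t=\theta\in\mathbb T$ as time. This does not change actions, and now $\mathsf v(\beta)=1$.

On the $j$-th stage, the Hamiltonian of Step 2 becomes $Q_t+U_t\circ A_t^{-1}$, where
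$$Q_t\circ A_t=\tfrac32\kappa(t)\ell_j^2,\qquad U_t=\kappa(t)\,u_j\circ\ell_j .$$
Here $\kappa$ is the time-change factor, which is smooth and positive on each closed stage. The linear form $\ell_j(w)=\omega(A_tw,b_j)$ is independent of $t$ on that stage, is nonzero, and has integer coefficients. So $U_t$ is $\mathbb Z^2$-periodic with positive mean, and every closed orbit of $U$ has action at least $1/600$.

Regard $U_t$ as a function on $\mathbb C^m$ depending only on the first coordinate. There is an absolute constant $\delta_0>0$ such that every closed absolutely continuous curve $w$ satisfies
$$\int_{\mathbb T}|\dot w-i\nabla U_t(w)|\,dt\le\delta_0\quad\Longrightarrow\quad\mathcal A_U(w)\ge\delta_0. \tag{13}$$
To see this for $m=1$, take curves for which the integral tends to $0$. After translating by $\mathbb Z^2$ and passing to a subsequence, their initial points converge. By Gronwall's inequality the curves converge in $W^{1,1}$ to a closed orbit, and the actions converge too. For general $m$, the remaining coordinates form a closed curve of length at most $\delta_0$, which changes the action by at most $\delta_0^2$.

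### Step 4. Strict convexity and smoothness in time

For $s\in[0,1]$ we have $\mathsf v(s\beta)\le s\,\mathsf v(\beta)$. Let $A^s_t$ be the planar loop obtained by replacing $\beta$ by $s\beta$. Let $Q_t^s$ be its Hamiltonian, and put $M^s=D^2(Q_t^s\circ A_t^s)$. By (12), $\det M^s\ge1-s^2$.

The matrix $M^1$ has rank one, and $M^s=M^1+O(1-s)$ uniformly in $t$. Diagonalizing $M^1$, we find
$$\det(M^s-\vartheta M^1)=(1-\vartheta)\det M^s+O\big((1-s)^2\big).$$
Fix $s<1$ so close to $1$ that this determinant and the corresponding trace are uniformly positive. Since $D^2U_t\ge-\vartheta M^1$, the matrices $M^s+\tau D^2U_t$, $0\le\tau\le1$, are uniformly positive definite.

Choose a smooth $\chi_0:\mathbb T\to[0,1]$, not identically zero and vanishing near the four corner times, with
$$\int_{\mathbb T}(1-\chi_0)\|U_t\|_{C^1}\,dt\le\delta_0/2 .$$
Round off the corners of $s\beta$ inside the intervals where $\chi_0=0$, obtaining a smooth closed curve $\tilde\beta$ with $\mathsf v(\tilde\beta)<1$. Local mollification achieves this, because $\mathsf v$ is convex in the velocity and continuous in the position.

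For $\tau\in[0,1]$, let $\tilde A_t^\tau$ be the loop given by $\tau\tilde\beta$ on the first coordinate of $\mathbb C^m$ and by $e^{it}$ on the others. Let $\tilde Q_t^\tau$ be its Hamiltonian. We omit the superscript when $\tau=1$, and note that $\tilde A_t^0=e^{it}$. (For general results on deforming positive loops, see [S].) The eigenvalues of the matrices
$$D^2\tilde Q_t^\tau\qquad\text{and}\qquad D^2(\tilde Q_t\circ\tilde A_t)+\tau\chi_0D^2U_t\qquad(t\in\mathbb T,\ 0\le\tau\le1) \tag{14}$$
lie between two positive absolute constants.

### Step 5. Cutting off $U$

Choose smooth functions $\varphi_1,\varphi_2:\mathbb R\to[0,1]$ as follows. The function $\varphi_1$ equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. The function $\varphi_2$ equals $1$ on $[-2,3]$ and is supported in $(-3,4)$. For large $R$, put $y(w)=(|w|-R)/\sqrt R$ and
$$W_t=\chi_0(t)\varphi_1(y)U_t-C\varphi_2(y).$$
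The closed orbits of the first summand have lengths, and hence actions, bounded independently of $R$. We fix $C$ so that $2\pi C$ exceeds this bound on the absolute value of the action.

The function $W$ is smooth and compactly supported. As $R\to\infty$,
$$D^2W_t=\chi_0\varphi_1(y)D^2U_t+o(1), \tag{15}$$
and $y$ varies by $o(1)$ along any closed orbit $w$ of $W$. For large $R$, every such orbit has $\mathcal A_W(w)\ge0$:

- If $y(w(0))\le-1$, then $\varphi_1(y)=1$ near the orbit, and (13) applies. So $\mathcal A_W(w)\ge\mathcal A_U(w)-\delta_0/2>0$.
- If $-1\le y(w(0))\le2$, then $\varphi_2(y)=1$ near the orbit. The action is positive by the choice of $C$.
- If $y(w(0))\ge2$, then $W=-C\varphi_2(y)$ near the orbit. This Hamiltonian is autonomous, with Hessian of norm less than $1$. Wirtinger's inequality $\|\dot w\|_2\le\|\ddot w\|_2$ forces $w$ to be constant. Its action is $2\pi C\varphi_2(y)\ge0$.

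Finally, $\int W>0$ for large $R$. Indeed, each $U_t$ has positive mean, and the shell $\{-3\le y\le4\}$ has volume $o(R^{2m})$. We fix $R$ large enough for all of this, and so that the error in (15) is less than half the lower bound in (14).

### Step 6. Cutting off the linear loop

We need a loop of symplectomorphisms that equals $\tilde A_t$ near $0$, equals $e^{it}$ near infinity, and has a convex Hamiltonian.

Let $k_t^\tau$ be the quadratic form generating the path $\tau\mapsto\tilde A_t^\tau$. For small $\sigma>0$ put
$$\chi(z)=\varphi_1(\sigma\log|z|),\qquad \hat k_t^\tau(z)=\chi(z)\,k_t^{\tau\chi(z)}(z).$$
For each $t$, let $\tau\mapsto\psi_t^\tau$ be the path generated by $\hat k_t^\tau$ and starting at $\psi_t^0=e^{it}$. Put $\psi_t=\psi_t^1$.

We use the standard variation formula for two-parameter families [Ba, Prop. 3.1.5]: the Hamiltonians $L_t^\tau$ generating $t\mapsto\psi_t^\tau$ can be normalized so that
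$$\partial_\tau(L_t^\tau\circ\psi_t^\tau)=(\partial_t\hat k_t^\tau)\circ\psi_t^\tau .$$
Thus the loop $\psi_t$ is generated by the function $L_t$ defined by
$$L_t\circ\psi_t=N+\int_0^1(\partial_t\hat k_t^\tau)\circ\psi_t^\tau\,d\tau. \tag{16}$$
Near $0$ we have $\psi_t=\tilde A_t$ and $L_t=\tilde Q_t$. Outside a compact set, $L_t=N$. Integrate (16) over a large ball and over $\mathbb T$. All the maps preserve that ball and its volume, and $\hat k$ is periodic in $t$. Hence
$$\int_{\mathbb T\times\mathbb C^m}(L-N)=0. \tag{17}$$

We claim that, uniformly in $t$ and $z_0\ne0$,
$$D^2L_t(z_0)=D^2\tilde Q_t^{\chi(z_0)}+O(\sigma). \tag{18}$$
Conjugate the construction by the dilation with factor $|z_0|$. This replaces $\chi$ by $\chi(|z_0|\,\cdot)$. On any fixed annulus, this function differs from the constant $\chi(z_0)$ by $O(\sigma)$ in $C^4$, uniformly in $z_0$. The vector fields are uniformly $O(|z|)$, so trajectories passing near the unit sphere stay in a fixed annulus. For a constant $\chi$, the construction gives exactly $\tilde A_t^\chi$ and $\tilde Q_t^\chi$. Smooth dependence of flows on their vector fields now gives (18).

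Fix $\sigma$ so small that the error in (18) is less than half the lower bound in (14). After conjugating by a large dilation, we may assume that $\psi_t=\tilde A_t$ and $L_t\circ\psi_t=\tilde Q_t\circ\tilde A_t$ on an open ball $D$ containing the supports of all the $W_t$. Set
$$G_t=L_t+W_t\circ\psi_t^{-1}.$$

Property 1 of Proposition 5 follows from (14), (15) and (18). Property 3 follows from (17) and $\int W>0$.

For property 2, note that the closed orbits of $G$ are the curves $\psi_t(w(t))$, where $w$ is a closed orbit of $W$. If $w$ lies in $D$, the action is $\mathcal A_W(w)\ge0$ by the change of frame. Otherwise $w$ is constant, and the action is that of an orbit of $L$. All orbits of $L$ are closed. They form a connected family of critical points of $\mathcal A_L$, so they all have the action of the orbit at the origin, which is $0$. This proves Proposition 5. ∎

### Step 7. The domains

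Take $g$ from Proposition 5 with $m=n-1$, supported in $\mathbb T\times\{|v|<R_0\}$. Let $\varphi:[0,\infty)\to[0,1]$ be smooth, vanish near $0$, and equal $1$ on $[\frac12,\infty)$. For $(re^{it},v)\in\mathbb C\times\mathbb C^{n-1}$ define
$$F_\epsilon=\tfrac12r^2+\tfrac12|v|^2+\varphi(r)\,\epsilon^2g(t,v/\epsilon),\qquad K_\epsilon=\{F_\epsilon<\tfrac12\}.$$
Then $\|F_\epsilon-N\|_{C^1}=O(\epsilon)$, and
$$D^2F_\epsilon=I\oplus\big(I+\varphi(r)D^2g_t(v/\epsilon)\big)+O(\epsilon).$$
So for small $\epsilon$ the domain $K_\epsilon$ is strongly convex, with principal curvatures in $[c_0/2,2C_0]$. The domains converge to $B$ in $C^1$ and are bounded in $C^2$. By interpolation they converge in $C^{1,\alpha}$ for all $\alpha<1$.

Where $|v|\ge\epsilon R_0$, the domain agrees with $B$. That part of the boundary is a union of Hopf circles of action $\pi$. Where $|v|<\epsilon R_0$, the domain is
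$$\{\tfrac12r^2<\tfrac12-\epsilon^2G_t(v/\epsilon)\}.$$
Therefore
$$\operatorname{vol}(K_\epsilon)=\operatorname{vol}(B)-\epsilon^{2n}\int g<\operatorname{vol}(B).$$

On the part of the boundary where $|v|<\epsilon R_0$, the flow of $F_\epsilon$ has $\dot t=1$, and $x=v/\epsilon$ is an orbit of $G$. Since $\lambda=\frac12r^2dt+\frac12\omega(v,dv)$, a closed characteristic along which $t$ increases by $2\pi k$ has action
$$k\pi+\epsilon^2\int_0^{2\pi k}\big(\lambda(\dot x)-G_t(x)\big)\,dt .$$
For $k=1$ this is at least $\pi$, by Proposition 5. The integrand is bounded independently of $\epsilon$ and $k$. So for $k\ge2$ the action is at least $k(\pi-O(\epsilon^2))>\pi$. Hence $\operatorname{sys}(K_\epsilon)=\pi$.

Finally, the Gromov width of $K_\epsilon$ is at most $(n!\operatorname{vol}K_\epsilon)^{1/n}<\pi$, while its Hofer–Zehnder capacity is $\pi$. This proves Theorem B. ∎
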